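\documentclass[leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Claim}{Claim}[Theorem]
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Extension of non-archimedean maps]{Extension of non-archimedean analytic maps to varieties of general type}
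\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the extension theorem of Kobayashi and Ochiai over complete algebraically closed non-archimedean fields, in every dimension and every characteristic. We also obtain the analytic invariance of logarithmic plurigenera and a second main theorem of Carlson--Griffiths type, truncated at level one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Kobayashi and Ochiai \cite{KO} proved that a meromorphic map of maximal rank into a compact complex space of general type extends across any nowhere dense analytic subset. This is the big Picard theorem for varieties of general type, and Campana \cite{Ca} carried it over to orbifold pairs.

The problem of finding big Picard theorems over non-archimedean fields is emphasized by Cherry \cite[\S3.8]{ChLect}. There the answer can depend on the reduction of the target. Curves are treated in \cite{ChPic, CR}. In higher dimension, extension and degeneracy theorems are known for targets with additional structure, such as a map to a semi-abelian variety \cite{CR, ACW, Mor} or a modular interpretation \cite{JV, Sun, OSZ}. To our knowledge, the analogue of the theorem of Kobayashi and Ochiai, whose only assumption on the target is that it be of general type, has not been established. The purpose of this paper is to prove it, with no condition on the reduction or on the residue characteristic.

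Let $k$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value. For example, $k$ may be $\mathbb{C}_p$ or a field of positive characteristic. Let $X$ be a smooth projective variety of dimension $n \geq 1$ over $k$, and $D = \sum_i D_i$ a simple normal crossing divisor on $X$, possibly empty. We fix $m_i \in \{2, 3, \ldots, \infty\}$ and set
\[
\Delta = \sum_i \Bigl(1 - \frac{1}{m_i}\Bigr) D_i .
\]
The pair $(X, \Delta)$ is \emph{of general type} if $K_X + \Delta$ is big.

Let $Y$ be a connected normal rigid analytic space, with field of meromorphic functions $\MM(Y)$. A \emph{meromorphic map} $f : Y \dashrightarrow X$ is a point of $X(\MM(Y))$. Every analytic map $Y \to X^{\an}$ defines one. We call $f$ \emph{non-degenerate} if it comes from an embedding $f^* : k(X) \to \MM(Y)$ and the pull-back of a non-zero rational $n$-form is non-zero on the smooth locus of $Y$. For an analytic map, this means that it is smooth at some point.

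We call $f$ a \emph{map to $(X, \Delta)$} if it does not factor through $D$ and every component of $f^*D_i$ has multiplicity at least $m_i$. For $m_i = \infty$, this requires $f^*D_i = 0$. Our main result is the following.

\begin{Main}[Extension theorem]
\label{thm:A}
Assume that $(X, \Delta)$ is of general type. Let $Z$ be a connected normal rigid analytic space and $A \subsetneq Z$ a closed analytic subset. Then every non-degenerate meromorphic map $Z \setminus A \dashrightarrow (X, \Delta)$ extends uniquely to a meromorphic map $Z \dashrightarrow X$.
\end{Main}

The cases $\Delta = 0$ and $\Delta = D$ are those of varieties of general type and of log general type. When the source is algebraic, we obtain the following.

\begin{Main}
\label{thm:B}
Assume that $(X, \Delta)$ is of general type, and let $U$ be a normal algebraic variety over $k$. Then every non-degenerate analytic map $U^{\an} \to (X, \Delta)$ is algebraic. If $k$ has characteristic zero, there are only finitely many such maps.
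\end{Main}

The same method gives a statement with no hypothesis on the rank of the map or on the positivity of the target.

\begin{Main}[Logarithmic poles]
\label{thm:C}
Let $Z$ be a smooth rigid analytic space, $E$ a simple normal crossing divisor on $Z$, and $f : Z \setminus E \to (X \setminus D)^{\an}$ any analytic map. Then, for every $m \geq 1$, pull-back by $f$ defines a homomorphism
\[
H^0\bigl(X, \Omega^1_X(\log D)^{\otimes m}\bigr) \longrightarrow
H^0\bigl(Z, \Omega^1_Z(\log E)^{\otimes m}\bigr).
\]
\end{Main}

Thus $f$ acts on global tensors as a morphism of log schemes would, even if it has an essential singularity along $E$. It follows that the logarithmic plurigenera of $X \setminus D$ depend only on $(X \setminus D)^{\an}$ (cf.\ Corollary~\ref{cor:inv}). Both assertions fail for complex analytic spaces. For the first, consider the map $\exp(1/z)$ to $\mathbb{C}^{\times}$. For the second, recall Serre's example of an $\AAA^1$-bundle over an elliptic curve which is biholomorphic to $(\mathbb{C}^{\times})^2$.

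Finally, we prove the analogue of the second main theorem of Carlson and Griffiths \cite{CG}. For hyperplanes in projective space, a non-archimedean second main theorem in several variables is due to Cherry and Ye \cite{CY}. The functions $T_f$ and $N$ are defined in \S5.

\begin{Main}[Second main theorem]
\label{thm:D}
Let $f : \AAA^{d, \an} \dashrightarrow X$ be a non-degenerate meromorphic map. Then, for $r \geq 1$,
\[
T_f(r, K_X + D) \leq N\bigl(r, (f^*D)_{\red}\bigr) - n \log r + O(1).
\]
\end{Main}

The proofs are elementary. Locally on $X$, a logarithmic tensor is a combination of products of forms $dg$ and $dt/t$. Its values on bounded derivations of a valued field are therefore bounded, uniformly in the field. We apply this to the Gauss norms on a shrinking family of tubes around a divisor of $Z$, and find that the pull-back of the tensor has at most a logarithmic pole. Ratios of pluricanonical forms then extend locally, and the local extensions glue because they are unique.

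The estimate just described belongs to a known circle of ideas. It expresses the boundedness of logarithmic tensors for the K\"ahler seminorm of Temkin \cite{Te}. In one variable it is the lemma on the logarithmic derivative, which is used to prove Picard theorems in \cite{CR, Sun}. Theorems~\ref{thm:A}, \ref{thm:B} and \ref{thm:D} concern maps of maximal rank only. We make no claim about the non-archimedean Green--Griffiths--Lang conjecture for curves.

\S1 contains two algebraic estimates for logarithmic tensors. In \S2, we deduce a removable singularity statement and Theorem~\ref{thm:C}. The extension theorem is proved in \S3. Maps between algebraic varieties are the subject of \S4, and the second main theorem is that of \S5.

\subsection*{Conventions and terminology}

\noindent
\textbf{1.} Analytic spaces are rigid analytic spaces over $k$, and ``locally'' refers to admissible coverings. The closed unit disc is denoted by $\BB$.

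\smallskip\noindent
\textbf{2.} Let $Y$ be a connected normal analytic space. We use the following standard facts (cf.\ \cite{Bo, Co, Lu}).
\begin{enumerate}
\item[(a)] The complement of a proper closed analytic subset of $Y$ is connected.
\item[(b)] $\MM(Y)$ is a field. It embeds in $\MM(Y')$ for every non-empty connected admissible open $Y' \subseteq Y$. If $Y$ is affinoid, it is the fraction field of $\OO(Y)$.
\item[(c)] An analytic function defined outside a closed analytic subset of codimension at least two extends to $Y$.
\item[(d)] If $Y$ is the analytification of a projective variety, then meromorphic functions on $Y$ are rational, and analytic sections of algebraic coherent sheaves are algebraic.
\end{enumerate}

\smallskip\noindent
\textbf{3.} A \emph{divisorial local ring} of $Y$ is the localization $R$ of some $\OO_{Y,y}$ at a prime of height one. A meromorphic function is analytic if and only if it lies in every such $R$. As $X$ is proper, a meromorphic map $f : Y \dashrightarrow X$ induces a morphism $\Spec(R) \to X$. The multiplicity of $f^*D_i$ at $R$ is the order of the pull-back of a local equation of $D_i$.

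\smallskip\noindent
\textbf{4.} We use Kiehl's tubular neighborhood theorem \cite[Theorem~1.18]{Ki}. Let $E$ be a smooth divisor on a smooth analytic space $Z$. Then, locally on $Z$, there are an equation $t$ of $E$ and $\epsilon \in |k^{\times}|$ such that $\{ |t| \leq \epsilon \} \simeq E \times \BB$, with $E$ corresponding to $E \times \{0\}$.

\smallskip\noindent
\textbf{5.} Let $F$ be a field over $k$, let $x \in (X \setminus D)(F)$, and let $\xi_1, \ldots, \xi_m$ be $k$-derivations of $F$. For a section $\varphi$ of $\Omega^1_X(\log D)^{\otimes m}$ defined near the image of $x$, we write
\[
\varphi(x; \xi_1, \ldots, \xi_m) \in F
\]
for the value of $x^*\varphi \in (\Omega^1_{F/k})^{\otimes m}$ on $\xi_1 \otimes \cdots \otimes \xi_m$. We regard $\Omega^q_X(\log D)$ as the subbundle of $\Omega^1_X(\log D)^{\otimes q}$ for which $\eta_1 \wedge \cdots \wedge \eta_q$ takes the value $\det(\eta_i(x; \xi_j))$. This is valid in every characteristic.

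\smallskip\noindent
\textbf{6.} A \emph{valued extension} of $k$ is a field $F \supseteq k$ with an absolute value extending that of $k$. For a $k$-derivation $\xi$ of $F$, we set
\[
\|\xi\| = \sup_{a \in F^{\times}} |\xi(a)|/|a|,
\]
and call $\xi$ \emph{bounded} if this is finite. By the Leibniz rule, the supremum may be taken over the non-zero elements of any subring with fraction field $F$.

\section{Logarithmic tensors over valued fields}

\subsection{Boundedness}

Let us first fix a system of charts. The variety $X$ is covered by open sets on which $\Omega^1_X(\log D)$ has a basis
\begin{equation}
\label{eq:basis}
\frac{dt_1}{t_1}, \ldots, \frac{dt_l}{t_l}, dt_{l+1}, \ldots, dt_n,
\end{equation}
where the $t_i$ are regular functions and $t_1, \ldots, t_l$ are equations of the components of $D$. Hence we can choose an ample line bundle $L$ and non-zero sections $u_0, \ldots, u_N$ of $L$, without common zero, such that a basis \eqref{eq:basis} exists on each $W_b = \{ u_b \neq 0 \}$.

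Let $F$ be a valued extension of $k$. We say that $x \in X(F)$ \emph{belongs to the $b$-th chart} if $x \in W_b(F)$ and $|(u_c/u_b)(x)| \leq 1$ for all $c$. Every point of $X(F)$ belongs to some chart. The charts do not change if $L$ and the $u_b$ are replaced by a common power.

\begin{Proposition}
\label{prop:bounded}
Let $\varphi \in H^0(W_b, \Omega^1_X(\log D)^{\otimes m})$. There is a constant $C$ with the following property. For every valued extension $F$ of $k$, every $x \in (X \setminus D)(F)$ belonging to the $b$-th chart, and all bounded $k$-derivations $\xi_1, \ldots, \xi_m$ of $F$,
\[
|\varphi(x; \xi_1, \ldots, \xi_m)| \leq C \|\xi_1\| \cdots \|\xi_m\|.
\]
In particular, if $\varphi$ is a global section, then one constant works for all $F$ and all $x \in (X \setminus D)(F)$.
\end{Proposition}

\begin{proof}
We start with functions.

\begin{Claim}
For $g \in \OO(W_b)$, there is a constant $C_g$, independent of $F$, such that $|g(x)| \leq C_g$ whenever $x$ belongs to the $b$-th chart.
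\end{Claim}

Since $L$ is ample, the morphism $(u_0 : \cdots : u_N) : X \to \PP^N$ is finite. So $g$ satisfies an equation
\[
g^e + P_1 g^{e-1} + \cdots + P_e = 0,
\]
where the $P_j$ are polynomials over $k$ in the $u_c/u_b$. Let $C_g \geq 1$ bound the absolute values of all their coefficients. Then $|P_j(x)| \leq C_g$. If $|g(x)| > C_g$, the first term of the equation would be strictly larger than all the others, which is impossible. This proves the claim.

\medskip
Now let $\xi$ be a bounded derivation of $F$. For $i \leq l$, we have $t_i(x) \neq 0$ and
\[
|(dt_i/t_i)(x; \xi)| = |\xi(t_i(x))|/|t_i(x)| \leq \|\xi\|.
\]
For $i > l$, we have
\[
|dt_i(x; \xi)| = |\xi(t_i(x))| \leq C_{t_i} \|\xi\|.
\]
The tensor $\varphi$ is a finite sum of terms $g \, \eta_1 \otimes \cdots \otimes \eta_m$, with $g \in \OO(W_b)$ and the $\eta_j$ taken from \eqref{eq:basis}. Multiplying the above estimates, we obtain the proposition.
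\end{proof}

\subsection{Orders of poles}

Next we consider discrete valuations which are trivial on $k$. Let $x \in (X \setminus D)(F)$, and let $\xi = (\xi_1, \ldots, \xi_n)$ be an $n$-tuple of $k$-derivations of $F$. For a local section $\varphi$ of $\OO_X(m(K_X + D))$, we write $J_{\xi}(\varphi) \in F$ for the value of $x^*\varphi$ on $(\xi_1 \otimes \cdots \otimes \xi_n)^{\otimes m}$. Explicitly,
\begin{equation}
\label{eq:jac}
J_{\xi}\bigl(g \, (dt_1 \wedge \cdots \wedge dt_n)^{\otimes m}\bigr) =
g(x) \det\bigl(\xi_j(t_i(x))\bigr)^m .
\end{equation}

\begin{Lemma}
\label{lem:pole}
Let $R \supseteq k$ be a discrete valuation ring with fraction field $F$. Let $x : \Spec(R) \to X$ be a $k$-morphism sending the generic point outside $D$, and let $o \in X$ be the image of the closed point. Assume that $\xi_j(R) \subseteq R$ for all $j$.
\begin{enumerate}
\item Let $\varphi$ be a section of $\OO_X(K_X + D)$ near $o$. Then $\ord J_{\xi}(\varphi) \geq -1$. If $o \notin D$, then $\ord J_{\xi}(\varphi) \geq 0$.
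\item Assume that, for each $i$, the multiplicity of $x^*D_i$ is either zero or at least $m_i$. Let $m\Delta$ be integral, and let $\varphi$ be a section of $\OO_X(m(K_X + \Delta))$ near $o$. Then $J_{\xi}(\varphi) \in R$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $D_1, \ldots, D_l$ be the components of $D$ through $o$. Take a basis \eqref{eq:basis} near $o$, and let $\omega$ be its wedge product. If $l = 0$, both assertions follow from \eqref{eq:jac}. So we assume $l \geq 1$.

(1) Let $\pi$ be a uniformizer of $R$. For $i \leq l$, write $t_i(x) = v_i \pi^{e_i}$ with $v_i \in R^{\times}$ and $e_i \geq 1$. Then
\[
x^*\Bigl(\frac{dt_i}{t_i}\Bigr) = \frac{dv_i}{v_i} + e_i \frac{d\pi}{\pi}.
\]
The factor $d\pi/\pi$ occurs at most once in each non-zero term of the wedge product. Hence $\pi J_{\xi}(\omega) \in R$. As $\omega$ generates $\OO_X(K_X + D)$ near $o$, we get (1).

(2) By hypothesis, $m_i \leq e_i < \infty$ for $i \leq l$. We can write
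\[
\varphi = g \, t_1^{m/m_1} \cdots t_l^{m/m_l} \, \omega^{\otimes m}
\]
with $g$ regular at $o$. Therefore, by (1),
\[
\ord J_{\xi}(\varphi) \geq m e_1/m_1 - m \geq 0. \qedhere
\]
\end{proof}

\section{Removable singularities}

A vector field is said to be \emph{tangent} to a reduced divisor if it preserves its ideal sheaf.

\begin{Proposition}
\label{prop:removable}
Let $Z$ be a connected smooth analytic space, $E$ a smooth divisor on $Z$, and $f : Z \setminus E \dashrightarrow X$ a meromorphic map which does not factor through $D$. Let $\xi_1, \ldots, \xi_m$ be analytic vector fields on $Z$ tangent to $E$, and let $\varphi \in H^0(X, \Omega^1_X(\log D)^{\otimes m})$. If the meromorphic function
\[
J = \varphi(f; \xi_1, \ldots, \xi_m)
\]
is analytic on $Z \setminus E$, then it extends to an analytic function on $Z$.
\end{Proposition}

\begin{proof}
An extension is unique if it exists, so the question is local on $Z$. The sets $\{ |t| \leq \epsilon \}$ and $\{ |t| \geq \epsilon \}$ in Kiehl's theorem form an admissible covering, and there is nothing to prove on the second. Thus we may assume that $Z = S \times \BB$ and $E = S \times \{0\}$, where $S$ is a connected smooth affinoid.

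Let $z$ be the coordinate of $\BB$, and expand
\[
J = \sum_{j \in \mathbb{Z}} a_j z^j \qquad (a_j \in \OO(S)).
\]
We have to show that $a_j = 0$ for $j < 0$. This can be checked on any non-empty affinoid subdomain of $S$. Since $S$ is smooth and $k$ is algebraically closed, we may therefore assume that $S = \BB^{d-1}$, with coordinates $w_2, \ldots, w_d$.

For $r \in |k^{\times}|$ with $r \leq 1$, set $Z_r = S \times \{ |z| = r \}$. The Gauss norm
\[
\Bigl| \sum_{j, I} c_{j,I} z^j w^I \Bigr|_r = \max_{j, I} |c_{j,I}| r^j
\]
on $\OO(Z_r)$ is multiplicative. It makes $\MM(Z_r)$ a valued extension $F_r$ of $k$.

\begin{Claim}
The norm of $\xi_i$ as a derivation of $F_r$ is bounded independently of $r$.
\end{Claim}

The derivations $z \, \partial/\partial z, \partial/\partial w_2, \ldots, \partial/\partial w_d$ do not increase $|\cdot|_r$ on $\OO(Z_r)$, because integers have absolute value at most one. So they have norm at most one on $F_r$. Since $\xi_i$ is tangent to $E$, it is a linear combination of them with coefficients in $\OO(Z)$. For such a coefficient $g$, we have $|g|_r \leq |g|_1$. This proves the claim.

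\medskip
The restriction of $f$ to $Z_r$ is a point of $(X \setminus D)(F_r)$. By the claim and Proposition~\ref{prop:bounded}, there is a constant $C'$ with $|J|_r \leq C'$ for all $r$. Hence $|a_j|_{\sup} \, r^j \leq C'$ for all $j$ and $r$. Letting $r$ tend to zero, we get $a_j = 0$ for $j < 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By uniqueness of the extension, we may assume that $Z$ is a connected affinoid on which $\Omega^1_Z(\log E)$ is free. Fix a basis, and let $\xi_1, \ldots, \xi_d$ be the dual basis. These vector fields are tangent to $E$.

The coefficients of $f^*\varphi$ are the functions $\varphi(f; \xi_{i_1}, \ldots, \xi_{i_m})$. They are analytic on $Z \setminus E$, because $f$ is an analytic map into $X \setminus D$. By Proposition~\ref{prop:removable}, they extend to $Z \setminus \Sing(E)$. Since $\Sing(E)$ has codimension at least two in $Z$, they extend to $Z$.
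\end{proof}

\section{Extension theorem}

Let $k(X, \Delta)$ be the subfield of $k(X)$ generated over $k$ by the ratios $\varphi/\psi$ of non-zero elements of $H^0(X, m(K_X + \Delta))$, for all $m \geq 1$ such that $m\Delta$ is integral. If $K_X + \Delta$ is big, then some multiple of it is linearly equivalent to the sum of a very ample divisor and an effective divisor, so that $k(X, \Delta) = k(X)$. Hence Theorem~\ref{thm:A} is a special case of the following theorem, in which $(X, \Delta)$ is arbitrary.

\begin{Theorem}
\label{thm:ext}
Let $Z$ be a connected normal analytic space, $A \subsetneq Z$ a closed analytic subset, and $f : Z \setminus A \dashrightarrow (X, \Delta)$ a non-degenerate meromorphic map. Then
\[
f^*\bigl(k(X, \Delta)\bigr) \subseteq \MM(Z).
\]
\end{Theorem}

\begin{proof}
Meromorphic extensions across $A$ are unique, so local ones glue. Thus we may assume that $Z$ is affinoid. Enlarging $A$, we may also assume that it is the reduced zero locus of a non-zero $h \in \OO(Z)$. Set
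\[
Z' = Z \setminus (\Sing(Z) \cup \Sing(A)), \qquad E = A \cap Z'.
\]
Then $Z'$ is smooth and connected, $E$ is a smooth divisor on $Z'$, and $Z \setminus Z'$ has codimension at least two.

As $Z$ is affinoid, its tangent sheaf is generated by global sections. Let $t_1, \ldots, t_n$ be a separating transcendence basis of $k(X)$. Since $f$ is non-degenerate, there are analytic vector fields $\xi_1, \ldots, \xi_n$ on $Z$ with
\[
\det\bigl(\xi_j(f^*t_i)\bigr) \neq 0 .
\]
Replacing $\xi_j$ by $h\xi_j$, we may assume that they are tangent to $E$ on $Z'$. We form $J_{\xi}$ with respect to the point $f \in X(\MM(Z \setminus A))$.

\begin{Claim}
For every $\varphi \in H^0(X, m(K_X + \Delta))$, we have $J_{\xi}(\varphi) \in \OO(Z)$.
\end{Claim}

The $\xi_j$ preserve every divisorial local ring of $Z' \setminus E$, and $f$ is a map to $(X, \Delta)$. By (2) of Lemma~\ref{lem:pole}, the function $J_{\xi}(\varphi)$ lies in all these rings. So it is analytic on $Z' \setminus E$.

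Since $\Delta \leq D$, the form $\varphi$ is a global section of $\Omega^1_X(\log D)^{\otimes mn}$. Therefore Proposition~\ref{prop:removable} shows that $J_{\xi}(\varphi)$ extends to $Z'$. As $Z$ is normal, it extends to $Z$. This proves the claim.

\medskip
Let $\varphi$ and $\psi$ be non-zero elements of $H^0(X, m(K_X + \Delta))$. By \eqref{eq:jac} and the choice of $\xi$, we have $J_{\xi}(\psi) \neq 0$ and
\[
f^*(\varphi/\psi) = J_{\xi}(\varphi)/J_{\xi}(\psi).
\]
By the claim, the right-hand side belongs to $\MM(Z)$.
\end{proof}

\begin{Remark}
Neither general type nor non-degeneracy can be omitted from Theorem~\ref{thm:A}.

(1) The uniformization $\GG_m^{\an} \to \GG_m^{\an}/q^{\mathbb{Z}}$ of a Tate curve is \'etale. It is not meromorphic at the origin, where its fibers accumulate.

(2) In characteristic $p$, non-degeneracy cannot be weakened to the injectivity of $f^*$. Let $X$ be the Fermat surface of degree $p^a + 1 \geq 5$. It is of general type, and $k(X)$ is a subfield of finite index in a rational function field $k(u, v)$ \cite{Sh}. Let $g$ be an entire function of one variable which is not a polynomial. Then $g$ grows faster than any polynomial, so it is transcendental. The substitution $u = z_1$, $v = z_2 + g(z_1)$ embeds $k(X)$ in $\MM(\AAA^{2,\an})$. The image is not contained in $k(z_1, z_2)$, since $z_2 + g(z_1)$ is algebraic over it. So this map does not extend to $\PP^{2,\an}$.
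\end{Remark}

\section{Analytic maps between algebraic varieties}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $f : U^{\an} \to (X, \Delta)$ be non-degenerate. Choose a dense affine open set $U_0 \subseteq U$ and a normal projective compactification $Y$ of $U_0$. By Theorem~\ref{thm:A},
\[
f^*(k(X)) \subseteq \MM(Y^{\an}) = k(U),
\]
so $f$ is a rational map.

Let $y \in U(k)$, and let $g$ be a function on $X$ regular at $f(y)$. Then $f^*g$ lies both in $k(U)$ and in $\OO_{U^{\an}, y}$. The latter ring is faithfully flat over $\OO_{U,y}$, so $f^*g \in \OO_{U,y}$. Hence $f$ is a morphism. It is dominant, and the algebraic and analytic multiplicities of $f^*D_i$ agree.

In characteristic zero, Bartsch and Javanpeykar \cite{BJ} proved that a normal variety has only finitely many dominant morphisms to a smooth projective pair $(X, \Delta)$ of general type. The cases $\Delta = 0$ and $\Delta = D$ go back to \cite{KO} and \cite{Ts}. This gives the second assertion.
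\end{proof}

For $V = X \setminus D$, we write $\overline{P}_m(V) = h^0(X, m(K_X + D))$. Following Campana \cite{Ca}, we call $(X, D)$ \emph{special} if, for every $q \geq 1$, each invertible subsheaf of $\Omega^q_X(\log D)$ has Iitaka dimension less than $q$.

\begin{Corollary}
\label{cor:inv}
Let $Y$ be a smooth projective variety and $E$ a simple normal crossing divisor on $Y$. Set $U = Y \setminus E$ and $V = X \setminus D$, and let $f : U^{\an} \to V^{\an}$ be a non-degenerate analytic map.
\begin{enumerate}
\item If $\dim U = \dim V$, then $\overline{P}_m(V) \leq \overline{P}_m(U)$ for all $m \geq 1$.
\item If $(Y, E)$ is special, then so is $(X, D)$.
\end{enumerate}
In particular, the logarithmic plurigenera, the logarithmic Kodaira dimension and specialness are invariants of the analytic space $V^{\an}$.
\end{Corollary}

\begin{proof}
By Theorem~\ref{thm:C} and GAGA, pull-back by $f$ sends global logarithmic tensors on $(X, D)$ to algebraic global logarithmic tensors on $(Y, E)$. It is injective, because $f$ is smooth at some point. It also respects the subbundles $\Omega^q(\log)^{\otimes m}$. Taking $q = n$, we get (1).

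For (2), suppose that $M \subseteq \Omega^q_X(\log D)$ is invertible and has Iitaka dimension at least $q \geq 1$. Choose non-zero sections $\varphi_0, \ldots, \varphi_q$ of some $M^{\otimes m}$ such that the ratios $\varphi_i/\varphi_0$ ($1 \leq i \leq q$) are algebraically independent. Then the $\psi_i = f^*\varphi_i$ are non-zero sections of $\Omega^q_Y(\log E)^{\otimes m}$, and
\[
\psi_i = f^*(\varphi_i/\varphi_0) \, \psi_0 .
\]

At every point of $U$, the value of $\psi_0$ is the $m$-th tensor power of a $q$-form. So the rational section of the projectivized bundle defined by $\psi_0$ factors through the Veronese embedding. It thus determines a saturated invertible subsheaf $M' \subseteq \Omega^q_Y(\log E)$.

Outside a closed set of codimension at least two, $M'$ is a subbundle and the $\psi_i$ are sections of ${M'}^{\otimes m}$. Hence they are sections of ${M'}^{\otimes m}$ on $Y$. Their ratios are algebraically independent, because $f^*$ is an embedding of fields. Therefore $(Y, E)$ is not special.
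\end{proof}

\section{Second main theorem}

\subsection{Counting functions and characteristic functions}

For an entire function $g = \sum_I c_I z^I$ on $\AAA^{d,\an}$ and $r > 0$, set $|g|_r = \max_I |c_I| r^{|I|}$. This is a multiplicative norm, non-decreasing in $r$. An entire function without zeros is constant. We recall the following well-known fact.

\begin{Lemma}
\label{lem:principal}
Every effective divisor $B$ on $\AAA^{d,\an}$ is the divisor of an entire function.
\end{Lemma}

\begin{proof}
After a translation, we may assume that $0 \notin B$. Let $r_j \in |k^{\times}|$ increase to infinity. Tate algebras are factorial, so $B$ has an equation $g_j$ on the polydisc of radius $r_j$. We normalize it by $g_j(0) = 1$.

The quotient $g_{j+1}/g_j$ is a unit on this polydisc with constant term one. Hence $|g_{j+1}/g_j - 1|_r \leq r/r_j$ for $r \leq r_j$. Therefore the $g_j$ converge on every polydisc, and the limit is an equation of $B$.
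\end{proof}

It follows that every meromorphic function on $\AAA^{d,\an}$ is a quotient of entire functions, so $|\cdot|_r$ extends to $\MM(\AAA^{d,\an})$. Moreover, every divisor has the form $B = \dv(g)$, with $g$ meromorphic and unique up to a constant. We define
\[
N(r, B) = \log |g|_r - \log |g|_1 \qquad (r \geq 1).
\]
This is additive in $B$, and non-negative if $B$ is effective. By Jensen's formula, it is the usual integrated counting function (cf.\ \cite{CY}).

Let $f : \AAA^{d,\an} \dashrightarrow X$ be a meromorphic map, and $M$ a line bundle on $X$ generated by sections $s_0, \ldots, s_e$. By Lemma~\ref{lem:principal}, the composite of $f$ with $(s_0 : \cdots : s_e)$ has a \emph{reduced representation} $(G_0 : \cdots : G_e)$. This means that the $G_a$ are entire and have no common zero in codimension one. We set
\[
T_f(r, M) = \log \max_a |G_a|_r .
\]
By the standard formalism of heights, this is independent of the sections and additive in $M$, up to $O(1)$. It extends by linearity to all line bundles. If $f^*$ is defined on $k(X)$ and $M$ has a non-zero section, then $T_f(r, M)$ is bounded below.

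\subsection{The main inequality}

Theorem~\ref{thm:D} follows from the next theorem, which keeps the ramification term.

\begin{Theorem}
\label{thm:smt}
Let $f : \AAA^{d,\an} \dashrightarrow X$ be non-degenerate. Choose an $n$-tuple $\xi = (\partial/\partial z_{i_1}, \ldots, \partial/\partial z_{i_n})$ such that $J_{\xi}$ does not vanish on non-zero rational $n$-forms. Regard $J_{\xi}$ as a meromorphic section of the dual of $f^*\OO_X(K_X + D)$, and set
\[
R_f = \dv(J_{\xi}) + (f^*D)_{\red}.
\]
Then $R_f$ is effective and, for $r \geq 1$,
\[
T_f(r, K_X + D) + N(r, R_f) \leq N\bigl(r, (f^*D)_{\red}\bigr) - n \log r + O(1).
\]
\end{Theorem}

\begin{proof}
The divisor $R_f$ is effective by (1) of Lemma~\ref{lem:pole}.

Let $L$ and $u_0, \ldots, u_N$ be as in \S1. Passing to a power, we may assume that $M = L(K_X + D)$ is generated by non-zero sections $s_0, \ldots, s_e$. Let $(G_a)$ and $(H_b)$ be reduced representations of the composites of $f$ with $(s_a)$ and $(u_b)$. The quotient $s_a/u_b$ is a section of $\OO_X(K_X + D)$ on $W_b$. By \eqref{eq:jac}, the non-zero meromorphic function
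\[
J = J_{\xi}(s_a/u_b) \, H_b/G_a
\]
does not depend on $a$ or $b$.

\begin{Claim}
$\dv(J) = R_f - (f^*D)_{\red}$.
\end{Claim}

Let $R$ be a divisorial local ring of $\AAA^{d,\an}$. Choose $a$ and $b$ such that $G_a$ and $H_b$ are units of $R$. Then $s_a/u_b$ generates $\OO_X(K_X + D)$ at the image of the closed point of $\Spec(R)$. Hence the order of $J$ at $R$ is the multiplicity of $\dv(J_{\xi})$ at $R$. This proves the claim.

\medskip
Fix $r \geq 1$, and let $F$ be the field $\MM(\AAA^{d,\an})$ with the absolute value $|\cdot|_r$. Then $\|\partial/\partial z_i\| \leq r^{-1}$ for all $i$. Choose $a$ and $b$ maximizing $|G_a|_r$ and $|H_b|_r$. The point $f \in X(F)$ then belongs to the $b$-th chart, so Proposition~\ref{prop:bounded} gives
\[
|J_{\xi}(s_a/u_b)|_r \leq C r^{-n}.
\]
There are only finitely many pairs $(a, b)$, so $C$ can be taken independent of $r$. Therefore
\[
\log |J|_r + T_f(r, M) - T_f(r, L) \leq - n \log r + O(1).
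\]
By the claim, $\log |J|_r = N(r, R_f) - N(r, (f^*D)_{\red}) + O(1)$, and the theorem follows.
\end{proof}

As a consequence, we have a defect relation for the truncated counting functions.

\begin{Corollary}
Let $H$ be an ample divisor on $X$, and let $B_1, \ldots, B_q \in |H|$ be divisors whose sum is reduced with simple normal crossings. Let $c$ be a rational number such that $K_X + cH$ has a non-zero section after multiplication by some positive integer. Then, for every non-degenerate $f : \AAA^{d,\an} \dashrightarrow X$,
\[
\sum_{i=1}^q \Bigl( 1 - \limsup_{r \to \infty}
\frac{N(r, (f^*B_i)_{\red})}{T_f(r, H)} \Bigr) \leq c .
\]
For hypersurfaces of degree $e$ in $\PP^n$, one may take $c = (n+1)/e$.
\end{Corollary}

\begin{proof}
The function $T_f(r, K_X) + c \, T_f(r, H)$ is bounded below. So Theorem~\ref{thm:smt}, applied to $D = B_1 + \cdots + B_q$, gives
\[
(q - c) \, T_f(r, H) \leq \sum_{i=1}^q N\bigl(r, (f^*B_i)_{\red}\bigr) + O(1).
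\]
Since $f$ is non-constant, $T_f(r, H)$ tends to infinity. Dividing by it, we obtain the corollary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW}
T. T. H. An, W. Cherry and J. T.-Y. Wang,
Algebraic degeneracy of non-Archimedean analytic maps,
arXiv:0708.0401.

\bibitem{BJ}
F. Bartsch and A. Javanpeykar,
Kobayashi--Ochiai's finiteness theorem for orbifold pairs of general type,
J. Inst. Math. Jussieu 23 (2024).

\bibitem{Bo}
S. Bosch,
Meromorphic functions on proper rigid analytic varieties,
S\'eminaire de Th\'eorie des Nombres de Bordeaux (1982--1983).

\bibitem{Ca}
F. Campana,
Orbifolds, special varieties and classification theory,
Ann. Inst. Fourier 54 (2004), 499--630.

\bibitem{CG}
J. Carlson and P. Griffiths,
A defect relation for equidimensional holomorphic mappings between algebraic varieties,
Ann. of Math. 95 (1972), 557--584.

\bibitem{ChPic}
W. Cherry,
Non-Archimedean big Picard theorems,
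arXiv:math/0207081.

\bibitem{ChLect}
W. Cherry,
Lectures on non-Archimedean function theory,
arXiv:0909.4509.

\bibitem{CR}
W. Cherry and M. Ru,
Rigid analytic Picard theorems,
Amer. J. Math. 126 (2004), 873--889.

\bibitem{CY}
W. Cherry and Z. Ye,
Non-Archimedean Nevanlinna theory in several variables and the non-Archimedean Nevanlinna inverse problem,
Trans. Amer. Math. Soc. 349 (1997), 5043--5071.

\bibitem{Co}
B. Conrad,
Irreducible components of rigid spaces,
Ann. Inst. Fourier 49 (1999), 473--541.

\bibitem{JV}
A. Javanpeykar and A. Vezzani,
Non-archimedean hyperbolicity and applications,
arXiv:1808.09880.

\bibitem{Ki}
R. Kiehl,
Die de Rham Kohomologie algebraischer Mannigfaltigkeiten \"uber einem bewerteten K\"orper,
Publ. Math. IH\'ES 33 (1967), 5--20.

\bibitem{KO}
S. Kobayashi and T. Ochiai,
Meromorphic mappings onto compact complex spaces of general type,
Invent. Math. 31 (1975), 7--16.

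\bibitem{Lu}
W. L\"utkebohmert,
Der Satz von Remmert--Stein in der nichtarchimedischen Funktionentheorie,
Math. Z. 139 (1974), 69--84.

\bibitem{Mor}
J. S. Morrow,
Non-Archimedean entire curves in closed subvarieties of semi-abelian varieties,
arXiv:1907.12864.

\bibitem{OSZ}
A. Oswal, A. N. Shankar and X. Zhu,
A $p$-adic analogue of Borel's theorem,
preprint (2024).

\bibitem{Sh}
T. Shioda,
An example of unirational surfaces in characteristic $p$,
Math. Ann. 211 (1974), 233--236.

\bibitem{Sun}
R. Sun,
Non-archimedean hyperbolicity of the moduli space of curves,
arXiv:2009.13096.

\bibitem{Te}
M. Temkin,
Metrization of differential pluriforms on Berkovich analytic spaces,
arXiv:1410.3079.

\bibitem{Ts}
R. Tsushima,
Rational maps to varieties of hyperbolic type,
Proc. Japan Acad. Ser. A 55 (1979), 95--100.

\end{thebibliography}

\end{document}
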